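\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label={\rm(\arabic*)}, ref={\rm\arabic*}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\SO}{SO}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\mh}{\mathfrak h}
\newcommand{\mt}{\mathfrak t}
\newcommand{\mpr}{\mathfrak p}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
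\newcommand{\cO}{\mathcal O}

\title[The motive and the zero-cycles of a K3 surface]{On the motive and the zero-cycles of a K3 surface\\ of low genus or of Picard number at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Kimura--O'Sullivan conjecture, and Voisin's conjecture on zero-cycles of self-products, for every complex projective K3 surface of Picard number at least $4$ and for infinitely many $19$-dimensional families, among which all those of genus at most $13$. The starting point is the recent theorem that Kuga--Satake correspondences are algebraic. It is first lifted to Chow motives in families whose fibred square is rationally connected, together with a description of the exterior square of the motive. The result is then carried to other K3 surfaces by isogenies. The last section contains the consequences for algebraic cycles on powers of the surface.
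\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Chow motive $\mh(S)$ of a complex projective K3 surface $S$ is the sum of Tate motives and of the transcendental motive $\mt(S)$ (\textit{cf.}~\cite{KMP}). The latter carries the transcendental Hodge structure $T(S)\subset H^2(S,\QQ)$ and the group $\CH_0(S)_{\hom}$ of $0$-cycles of degree zero.

Two long-standing conjectures describe this motive. According to Kimura and O'Sullivan (\cite{Kim}, \cite{And}), it should be finite-dimensional; more precisely, it is expected to be a direct summand of the motive of an abelian variety. According to Voisin (\cite{Voi96}), the equality $h^{2,0}(S)=1$ should force
\begin{equation}\label{eq_voisin}
z\times z'=z'\times z\quad\text{in }\CH_0(S\times S),\qquad\text{for all }z,z'\in\CH_0(S)_{\hom}.
\end{equation}

Finite-dimensionality is known in Picard number at least $19$ (\cite{Ped}) and for various special families, see \cite{BL}, \cite{FF} and \cite{Gu}. The identity \eqref{eq_voisin} is known for Kummer surfaces and for some other special families (\cite{Voi96}, \cite{Lat16}). To our knowledge, neither statement had been established for any K3 surface of Picard number $1$ with very general periods.

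Classically associated to $T(S)$ is the Kuga--Satake abelian variety $A_S$, which comes with an embedding of Hodge structures $T(S)\hookrightarrow H^2(A_S\times A_S,\QQ)$. The following is proven in the preprint \cite{OAIa}.

\begin{theorem}\label{thm_KS}
For every complex projective K3 surface $S$, the Kuga--Satake embedding $T(S)\hookrightarrow H^2(A_S\times A_S,\QQ)$ is induced by an algebraic cycle with rational coefficients.
\end{theorem}

This is a statement about cohomology classes. Our purpose is to draw from it statements modulo rational equivalence. All the theorems below rely on it.

By a \emph{complete family of genus $g$}, we mean a smooth projective family of K3 surfaces $\cS\to B$ over a smooth irreducible quasi-projective base, together with a class $h\in\CH^1(\cS)_\QQ$ which restricts to a primitive polarisation of degree $2g-2$ on each fibre, such that $B$ dominates the moduli space $\mathcal F_g$. We say that the family has \emph{rationally connected square} if a smooth compactification of $\cS\times_B\cS$ is rationally connected. We denote by $\mpr(S_b)$ the primitive motive of a fibre, see \eqref{eq_projector}.

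The first section is about such families.

\begin{theorem}\label{thm_family}
Let $\cS\to B$ be a complete family with rationally connected square. For every $b$ in a dense Zariski open subset of $B$,
\begin{enumerate}
\item the motive $\mpr(S_b)$ is of abelian type,
\item there is a smooth projective curve $C$ such that $\bigwedge^2\mpr(S_b)$ is a direct summand of $\mh^1(C)\otimes\mh^1(C)(-1)$.
\end{enumerate}
\end{theorem}

The rational equivalences obtained in this way are not confined to the fibres of the family. Consider the following condition on a projective K3 surface $S$:
\begin{equation}\label{eq_star}\tag{$*$}
\begin{gathered}
\NS(S)\text{ contains a class of self-intersection }2dm^2,\\
\text{with }m\geq1\text{ and }d\in\{1,2,3,5,6,7,10,11,17,19\}.
\end{gathered}
\end{equation}
In the second section, we use isogenies to obtain our main result.

\begin{theorem}\label{thm_main}
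Let $S$ be a complex projective K3 surface satisfying \eqref{eq_star}. Then $\mt(S)$ is a direct summand of the Chow motive $\mh^2(A_S\times A_S)$; in particular, $\mh(S)$ is finite-dimensional. Moreover, $\bigwedge^2\mt(S)$ is a direct summand of $\mh^1(C)\otimes\mh^1(C)(-1)$ for some smooth projective curve $C$.

Condition \eqref{eq_star} is satisfied by
\begin{enumerate}
\item every projective K3 surface of Picard number at least $4$,
\item every projective K3 surface with a genus one fibration,
\item every polarised K3 surface of genus $g\leq13$ or $17\leq g\leq21$, and more generally of genus $dm^2+1$ with $d,m$ as above.
\end{enumerate}
\end{theorem}

The last section deals with cycles on the powers of $S$. We denote by $o_S$ the Beauville--Voisin $0$-cycle (\cite{BV}).

\begin{theorem}\label{thm_cycles}
Let $S$ be a complex projective K3 surface satisfying \eqref{eq_star}.
\begin{enumerate}
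\item Voisin's identity \eqref{eq_voisin} holds, with integral coefficients.
\item A correspondence $\Gamma\in\CH^2(S\times S)_\QQ$ which annihilates $H^{2,0}(S)$ acts nilpotently on $\CH_0(S)_{\hom}$. If moreover ${}^t\Gamma=-\Gamma$, it acts as zero.
\item For every $n$, the subalgebra of $\CH^*(S^n)_\QQ$ generated by the pull-backs of divisors, of $o_S$ and of the diagonal injects into cohomology.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rmk_credit}
The closest earlier work is \cite{Voi14}. Proposition \ref{prop_nilpotence} below is a form of the nilpotence criterion of that paper, and Voisin observed there that, for K3 surfaces of low genus, it would give motives of abelian type under the variational Hodge conjecture. Item (1) of Theorem \ref{thm_family} is thus her argument, with Theorem \ref{thm_KS} in place of the conjecture. Kuga--Satake cycles have been spread out in special families in \cite{Lat18} and \cite{Gu}. What we add is the description of the exterior square, which gives Voisin's identity, and the passage from the general member of a family to all the surfaces satisfying \eqref{eq_star}.

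We do not reach all K3 surfaces. Those which fail \eqref{eq_star} have Picard number at most $3$; the very general one of genus $14$ is the first example.
\end{remark}

\section{Families with rationally connected square}

Let us collect the facts about motives that we need before proving Theorem \ref{thm_family}. From now on, Chow groups and cohomology have rational coefficients, unless stated otherwise. Motives are contravariant Chow motives over $\CC$, so that $\CH^i(M(-1))=\CH^{i-1}(M)$.

A motive is \emph{of abelian type} if it is a direct summand of a finite sum of Tate twists of motives of abelian varieties. This class contains the motives of curves and is stable under tensor products. Such a motive is finite-dimensional, so that its homologically trivial endomorphisms are nilpotent (\cite[Proposition 7.5]{Kim}).

\begin{lemma}\label{lem_split}
Let $u\colon M\to N$ be a morphism between motives of abelian type. If $u$ is injective on cohomology, it has a left inverse. If it is bijective on cohomology, it is an isomorphism.
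\end{lemma}

\begin{proof}
Homological and numerical equivalence agree on complex abelian varieties (\cite{Lie}). By \cite{Jan}, the homological motives of abelian type therefore form a semisimple abelian category. Cohomology is a faithful functor on it, so $u$ is a monomorphism there, hence splits. We get a morphism of Chow motives $v\colon N\to M$ such that $v\circ u-\id_M$ is homologically trivial, hence nilpotent. Thus $v\circ u$ is invertible, and we can assume $v\circ u=\id_M$.

If $u$ is bijective on cohomology, $\id_N-u\circ v$ is a homologically trivial idempotent, so it is zero.
\end{proof}

Let now $\cS\to B$ be a complete family of genus $g$. Set $\cT:=\cS\times_B\cS$, denote by $h_1,h_2$ the two pull-backs of $h$, and let
\begin{equation}\label{eq_projector}
\pi:=\Delta_{\cS/B}-\frac{1}{2g-2}\left(h_1^2+h_1h_2+h_2^2\right)\in\CH^2(\cT).
\end{equation}
For each $b\in B$, the restriction $\pi_b$ is a symmetric projector. It defines the motive $\mpr(S_b):=(S_b,\pi_b)$, whose cohomology is $P_b:=h^\perp\subset H^2(S_b,\QQ)$. The complementary summand in $\mh(S_b)$ is $\mathbf 1\oplus\mathbf 1(-1)\oplus\mathbf 1(-2)$.

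We include the proof of the following version of Voisin's criterion (\cite{Voi14}).

\begin{proposition}\label{prop_nilpotence}
Assume that $\cS\to B$ has rationally connected square. Let $Z\in\CH^2(\cT)$ be a cycle whose restriction $Z_b$ to each fibre is homologically trivial. Then $\pi_b\circ Z_b\circ\pi_b$ is nilpotent for every $b\in B$.
\end{proposition}

\begin{proof}
(1) Let us first replace $Z$ by a cycle which is homologically trivial on $\cT$. Denote by $q\colon\cT\to B$ the projection. The operator $\Theta\colon W\mapsto\pi\circ W\circ\pi$ is the action of the relative correspondence $\pi\times_B\pi$ on $\cT$. Its action on $H^4(\cT)$ comes from an endomorphism of $Rq_*\QQ$, so it preserves the Leray filtration $L^\bullet$. As $\pi_b$ annihilates $H^0(S_b)$ and $H^4(S_b)$, this endomorphism is zero on $R^jq_*\QQ$ for $j\neq4$.

The quotient $L^p/L^{p+1}$ is a subquotient of $H^p(B,R^{4-p}q_*\QQ)$. It vanishes for $p$ odd and for $p>4$, and $\Theta$ is zero on it for $p=2,4$. By assumption, $[Z]\in L^1$. So $Z':=\Theta^2(Z)$ has trivial class in $H^4(\cT)$, and $Z'_b=\pi_b\circ Z_b\circ\pi_b$.

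(2) Let $\overline\cT$ be a smooth projective compactification of $\cT$ whose boundary is a simple normal crossing divisor $\bigcup_iD_i$. Extend $Z'$ to a cycle $\overline Z$ on $\overline\cT$. Its class vanishes on $\cT$, so by \cite[Corollaire 8.2.8]{Del} it lies in the image of the Gysin morphism
$$
\bigoplus_iH^2(D_i)(-1)\longrightarrow H^4(\overline\cT).
$$
Polarisable Hodge structures being semisimple, it is the image of a Hodge class, which is algebraic by the Lefschetz theorem on $(1,1)$-classes. After subtracting a cycle supported on the boundary, we can thus assume that $\overline Z$ is homologically trivial.

(3) As $\overline\cT$ is rationally connected, $\CH_0(\overline\cT)=\QQ$. By \cite[Theorem 1]{BS}, homological and algebraic equivalence then coincide for codimension $2$ cycles on $\overline\cT$. So $\overline Z$ is algebraically trivial, and so is its restriction $Z'_b$ to $S_b\times S_b$. An algebraically trivial self-correspondence is nilpotent by \cite{Voe} and \cite{Voi96}.
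\end{proof}

The exterior square will be handled by the following construction. Let $A$ be an abelian variety of dimension $n\geq2$ with an ample class $\theta$, and let $V:=H^1(A,\QQ)$. We have the morphisms of Hodge structures
$$
\iota\colon H^2(A)\longrightarrow V\otimes V,\quad u\wedge v\longmapsto u\otimes v-v\otimes u,
$$
$$
\psi\colon V\otimes V\longrightarrow\QQ(-1),\quad u\otimes v\longmapsto\int_Au\wedge v\wedge\theta^{n-1}.
$$
Set $c:=\id_V\otimes\psi\otimes\id_V\colon V^{\otimes4}\to V\otimes V(-1)$. To a morphism of Chow motives $\gamma\colon\mpr(S_b)\to\mh(A)$, we attach
\begin{equation}\label{eq_mu}
\begin{aligned}
\mu_\gamma\colon\textstyle\bigwedge^2P_b&\longrightarrow V\otimes V(-1),\\
x\wedge y&\longmapsto c(\iota\gamma x\otimes\iota\gamma y)-c(\iota\gamma y\otimes\iota\gamma x).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem_mu}
The map $\mu_\gamma$ is induced by a morphism of Chow motives $\bigwedge^2\mpr(S_b)\to\mh^1(A)\otimes\mh^1(A)(-1)$. If $\sigma\in H^{2,0}(S_b)$ satisfies $\gamma\sigma\neq0$, then $\mu_\gamma(\sigma\wedge\bar\sigma)\neq0$.
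\end{lemma}

\begin{proof}
The map $\iota$ is the pull-back by the addition $A\times A\to A$, followed by the projection to $\mh^1(A)\otimes\mh^1(A)$. The map $\psi$ is the restriction to the diagonal, followed by the product with $\theta^{n-1}$ and the push-forward to a point. So both come from morphisms of Chow motives, which gives the first assertion.

Choose a basis $(u_j)$ of $V^{1,0}$ such that $\sqrt{-1}\,\psi(u_j\otimes\bar u_k)=\delta_{jk}$. Write $\iota\gamma\sigma=\sum a_{jk}u_j\otimes u_k$, where $a=(a_{jk})$ is a non-zero skew-symmetric matrix. Then
$$
c(\iota\gamma\sigma\otimes\iota\gamma\bar\sigma)=-\sqrt{-1}\,\sum_{j,l}(a\bar a)_{jl}\,u_j\otimes\bar u_l\ \in V^{1,0}\otimes V^{0,1}.
$$
This is non-zero, since $a\bar a$ has trace $-\sum|a_{jk}|^2$. The other term of \eqref{eq_mu} lies in $V^{0,1}\otimes V^{1,0}$, so the two cannot cancel.
\end{proof}

We are now in a position to prove Theorem \ref{thm_family}.

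\begin{proof}[Proof of Theorem \ref{thm_family}]
(1) We begin with a very general fibre. Let $k\subset\CC$ be a countable algebraically closed field over which $\cS\to B$ and $h$ are defined. Choose $b_0\in B(\CC)$ which lies on no proper closed subvariety defined over $k$, and such that the Hodge group of $P_{b_0}$ is $\SO(P_{b_0})$. This is possible: the family being complete, the second condition holds at a very general point (see \cite[Chapter 6]{Huy16}).

The standard and the adjoint representations of $\SO_{21}$ are absolutely irreducible. Hence $P_{b_0}=T(S_{b_0})$, the Hodge endomorphisms of $P_{b_0}$ are the rational scalars, and $\bigwedge^2P_{b_0}$ is a simple Hodge structure.

By Theorem \ref{thm_KS}, there are an abelian variety $A$, of dimension $n\geq2$, and a cycle $\Gamma\in\CH^2(S_{b_0}\times A)$ such that
$$
\gamma:=\Gamma\circ\pi_{b_0}\colon\mpr(S_{b_0})\longrightarrow\mh(A)
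$$
is injective on cohomology. Fix an ample class $\theta$ on $A$, and set
$$
\delta:=\pi_{b_0}\circ\left({}^t\Gamma\cdot\theta^{n-2}\right)\colon\mh(A)\longrightarrow\mpr(S_{b_0}).
$$
For $0\neq\sigma\in H^{2,0}(S_{b_0})$, the Hodge--Riemann relations give
$$
\int_{S_{b_0}}\delta\gamma\sigma\wedge\bar\sigma=\int_A\gamma\sigma\wedge\overline{\gamma\sigma}\wedge\theta^{n-2}>0.
$$
So $\delta\circ\gamma$ acts on $P_{b_0}$ as a non-zero rational number, by which we divide $\delta$. By Lemma \ref{lem_mu}, $\mu_\gamma$ is non-zero, and its source is simple. We have obtained that
\begin{equation}\label{eq_two_conditions}
\delta\circ\gamma\text{ acts as the identity on primitive cohomology, and }\mu_\gamma\text{ is injective.}
\end{equation}

(2) Let us spread out these data. The point $b_0$ embeds $k(B)$ in $\CC$, and $A$, $\theta$, $\Gamma$ are defined over a finitely generated extension of $k(B)$ in $\CC$. So there are a smooth irreducible $k$-variety $B'$ dominating $B$, a polarised abelian scheme $\mathcal A\to B'$ and a codimension $2$ cycle on $\cS\times_B\mathcal A$, whose fibre at some point $b_0'\in B'(\CC)$ above $b_0$ is $(A,\theta,\Gamma)$. The formulas of step (1), with the same normalising constant, define relative correspondences over $B'$. For $b'\in B'(\CC)$ above $b$, they restrict to morphisms
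$$
\mpr(S_b)\xrightarrow{\ \gamma_{b'}\ }\mh(A_{b'})\xrightarrow{\ \delta_{b'}\ }\mpr(S_b).
$$
The induced maps on cohomology, as well as the maps $\mu_{\gamma_{b'}}$, are the stalks of morphisms of local systems. As $B'(\CC)$ is connected, \eqref{eq_two_conditions} holds at every point of $B'(\CC)$.

We now replace $B'$ by an irreducible subvariety which is generically finite and dominant over $B$. After shrinking $B$, we can assume that $B'\to B$ is finite \'etale, say of degree $r$. The family still has rationally connected square.

(3) Push forward the relative cycle $\delta\circ\gamma$ by the \'etale cover $\cT\times_BB'\to\cT$, and divide by $r$. We get a cycle $e\in\CH^2(\cT)$ such that
$$
e_b=\frac1r\sum_{b'\mapsto b}\delta_{b'}\circ\gamma_{b'}\ \in\End\left(\mpr(S_b)\right)
$$
for every $b\in B$. By \eqref{eq_two_conditions}, $e_b-\pi_b$ is homologically trivial. Since $e_b-\pi_b=\pi_b\circ(e_b-\pi_b)\circ\pi_b$, Proposition \ref{prop_nilpotence} says that it is nilpotent. So $e_b$ is an automorphism of $\mpr(S_b)$. It factors through $\bigoplus_{b'\mapsto b}\mh(A_{b'})$, of which $\mpr(S_b)$ is therefore a direct summand. This proves the first item.

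(4) Fix $b'$ above $b$, and let $C\subset A_{b'}$ be a smooth complete intersection curve of very ample divisors. The restriction $\mh^1(A_{b'})\to\mh^1(C)$ is injective on cohomology. Together with Lemma \ref{lem_mu} and \eqref{eq_two_conditions}, this gives a morphism
$$
\textstyle\bigwedge^2\mpr(S_b)\longrightarrow\mh^1(C)\otimes\mh^1(C)(-1)
$$
which is injective on cohomology. Its source is of abelian type by step (3), so Lemma \ref{lem_split} gives the second item.
\end{proof}

It remains to supply families to which the theorem applies.

\begin{proposition}\label{prop_families}
For $g\in\{3,4,5,6,7,8,11,12,18,20\}$, there is a complete family of genus $g$ with rationally connected square.
\end{proposition}

\begin{proof}
(1) Assume $g\neq11$. A general polarised K3 surface of genus $g$ is then the zero locus of a section of a globally generated homogeneous vector bundle $E$ on a rational homogeneous variety $Y$. This is classical for $g\leq5$ and is due to Mukai (\cite{Muk88}, \cite{Muk92}) in the other cases; see \cite{PSY} for a summary. The pairs are the following, where $\mathcal U$ is the tautological subbundle and $\mathcal V$ is the dual spinor bundle of rank $2$:
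$$
\begin{array}{c|c|c}
g&Y&E\\ \hline
3&\PP^3&\cO(4)\\
4&\PP^4&\cO(2)\oplus\cO(3)\\
5&\PP^5&\cO(2)^{\oplus3}\\
6&\Gr(2,5)&\cO(1)^{\oplus3}\oplus\cO(2)\\
7&\OG^+(5,10)&\cO(1)^{\oplus8}\\
8&\Gr(2,6)&\cO(1)^{\oplus6}\\
12&\Gr(3,7)&(\wedge^2\mathcal U^*)^{\oplus3}\oplus\cO(1)\\
18&\OG(3,9)&\mathcal V^{\oplus5}\\
20&\Gr(4,9)&(\wedge^2\mathcal U^*)^{\oplus3}
\end{array}
$$
Let $B\subset H^0(Y,E)$ be the open set of sections transverse to the zero section, and let $\cS\to B$ be the family of their zero loci. The variety $\cT$ is smooth and irreducible.

Write $Y=G/Q$, with $G$ semisimple and simply connected. The group $G$ acts on $\cT$, and the projection $\cT\to Y\times Y$ is equivariant. By the Bruhat decomposition, $G$ has finitely many orbits in $Y\times Y$, so one orbit $O$ is dense in the image of $\cT$. By homogeneity, the evaluation $H^0(Y,E)\to E_x\oplus E_y$ has constant rank for $(x,y)\in O$, and its kernel is a vector bundle over $O$. The preimage of $O$ in $\cT$ is a dense open subset both of $\cT$ and of this vector bundle. As $O$ is dominated by the rational variety $G$, we conclude that $\cT$ is unirational.

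(2) For $g=11$, we take the universal family over a smooth dense open subset of $\mathcal F_{11}$ parametrising polarised surfaces without automorphisms. Then $\cT$ is birational to the moduli space of $2$-pointed K3 surfaces of genus $11$, which is unirational by \cite{Bar}.
\end{proof}

\section{Isogeny class of a K3 surface}

Let $S$ be a projective K3 surface. Recall that a K3 surface $S'$ is \emph{isogenous} to $S$ if there is a Hodge isometry $H^2(S,\QQ)\simeq H^2(S',\QQ)$. We will use the following result of Huybrechts (\cite[Theorem 0.2]{Huy19}).

\begin{theorem}\label{thm_huybrechts}
Isogenous complex projective K3 surfaces have isomorphic Chow motives.
\end{theorem}

Theorem \ref{thm_family} applies only over an unspecified open subset of $B$. The next proposition shows that this is enough, because an isogeny class which meets a complete family meets every open part of it.

\begin{proposition}\label{prop_isogeny}
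Assume that $\NS(S)_\QQ$ contains a class $v$ with $v^2=2g-2$, and let $\cS\to B$ be a complete family of genus $g$. Then every dense Zariski open subset $B^0\subset B$ contains a point $b$ such that $S_b$ is isogenous to $S$.
\end{proposition}

\begin{proof}
Choose a small ball $U\subset B^0$ and identify the lattices $H^2(S_b,\ZZ)$, for $b\in U$, with a fixed lattice $\Lambda\ni h$. Let $P:=h^\perp\subset\Lambda_\QQ$, and consider the period domain
$$
\mathcal D:=\left\{[\omega]\in\PP(P_\CC),\ \omega^2=0,\ \omega\cdot\bar\omega>0\right\}.
$$
As $B$ dominates $\mathcal F_g$, the local Torelli theorem shows that the image of the period map $U\to\mathcal D$ contains a non-empty open subset $\Omega$.

The quadratic spaces $H^2(S,\QQ)$ and $\Lambda_\QQ$ are isometric, and $v^2=h^2\neq0$. By Witt's theorem, there is an isometry $\phi\colon H^2(S,\QQ)\to\Lambda_\QQ$ with $\phi(v)=h$. If $\sigma$ generates $H^{2,0}(S)$, then $\sigma\cdot v=0$, so that $[\phi(\sigma)]\in\mathcal D$.

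The points of $\mathcal D$ are the oriented positive planes of $P_\RR$, so the orthogonal group $O(P_\RR)$ acts transitively on $\mathcal D$. Every element of $O(P_\RR)$ is a product of reflections in non-isotropic vectors, and these vectors can be approximated by rational ones. Hence $O(P)$ is dense in $O(P_\RR)$, and there is a $u\in O(P)$ such that $[u\phi(\sigma)]\in\Omega$. This point is the period of $S_b$ for some $b\in U$.

Extend $u$ to $\Lambda_\QQ$ by $u(h)=h$. Then $u\circ\phi\colon H^2(S,\QQ)\to H^2(S_b,\QQ)$ is an isometry which maps $H^{2,0}(S)$ to $H^{2,0}(S_b)$; \textit{i.e.}, it is a Hodge isometry.
\end{proof}

Notice that the class $v$ is not required to be integral, nor nef. This is what makes the hypothesis so easy to satisfy.

\begin{lemma}\label{lem_represent}
If $S$ has Picard number at least $4$, or has a genus one fibration, then $S$ satisfies \eqref{eq_star} with $d=1$.
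\end{lemma}

\begin{proof}
It is enough to show that the non-degenerate quadratic space $\NS(S)_\QQ$ represents $2$, since we can then clear denominators. If it contains a non-zero isotropic vector, it contains a hyperbolic plane, hence represents every rational number. This covers the second case, the class of a fibre being isotropic.

In the first case, $\NS(S)_\QQ\oplus\langle-2\rangle$ is indefinite of rank at least $5$. By Meyer's theorem, there is a pair $(w,t)\neq(0,0)$ with $w^2=2t^2$. If $t\neq0$, then $(w/t)^2=2$. If $t=0$, then $w$ is a non-zero isotropic vector and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
(1) For the genera of Proposition \ref{prop_families}, the integer $g-1$ takes the values $2,3,4,5,6,7,10,11,17,19$. Up to squares, these are the integers $d$ of \eqref{eq_star}. So if $S$ satisfies \eqref{eq_star}, then $\NS(S)_\QQ$ contains a class of square $2g-2$ for one of these genera. Let $\cS\to B$ be the corresponding family, and let $B^0$ be the open subset given by Theorem \ref{thm_family}. By Proposition \ref{prop_isogeny} and Theorem \ref{thm_huybrechts}, there are a point $b\in B^0$ and an isomorphism $\mh(S)\simeq\mh(S_b)$.

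The motive $\mh(S_b)$ is the sum of $\mpr(S_b)$ and of Tate motives, so it is of abelian type. Hence $\mh(S)$ and its summand $\mt(S)$ are of abelian type, and in particular finite-dimensional.

(2) Theorem \ref{thm_KS}, applied this time to $S$ itself, gives a morphism $\mt(S)\to\mh^2(A_S\times A_S)$ which is injective on cohomology. By step (1) and Lemma \ref{lem_split}, it has a left inverse.

(3) The isomorphism $\mh(S)\simeq\mh(S_b)$ induces an isomorphism of Hodge structures in degree $2$, which maps $T(S)$ onto $T(S_b)\subset P_b$. So the composition
$$
\mt(S)\longrightarrow\mh(S)\simeq\mh(S_b)\longrightarrow\mpr(S_b)
$$
is injective on cohomology. By Lemma \ref{lem_split}, $\mt(S)$ is a direct summand of $\mpr(S_b)$. Thus $\bigwedge^2\mt(S)$ is a direct summand of $\bigwedge^2\mpr(S_b)$, hence of $\mh^1(C)\otimes\mh^1(C)(-1)$.

(4) The first two items of the list are Lemma \ref{lem_represent}. For the third, a polarisation of genus $g$ has square $2(g-1)$, and each of the integers $1,\dots,12$ and $16,\dots,20$ is of the form $dm^2$ with $d$ as in \eqref{eq_star}.
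\end{proof}

\begin{remark}
The list of integers in \eqref{eq_star} enters only through Proposition \ref{prop_families}. Any further genus $g$ for which the moduli space of $2$-pointed K3 surfaces is shown to be rationally connected adds the square-free part of $g-1$ to it.
\end{remark}

\section{Cycles on the powers of a K3 surface}

Let $S$ be a projective K3 surface satisfying \eqref{eq_star}. We recall that $\mt(S)$ is defined by the symmetric projector
$$
\pi_{\mathrm{tr}}:=\Delta_S-o_S\times S-S\times o_S-\sum_iD_i\times D_i^\vee,
$$
where $(D_i)$ and $(D_i^\vee)$ are dual bases of $\NS(S)_\QQ$. It acts as the identity on $\CH_0(S)_{\hom}$. The group $\CH^i(\bigwedge^2\mt(S))$ consists of the cycles in $\CH^i(S\times S)$ which are fixed by $\pi_{\mathrm{tr}}\times\pi_{\mathrm{tr}}$ and change sign when the two factors are exchanged.

\begin{proposition}\label{prop_chow_wedge}
We have $\CH^4(\bigwedge^2\mt(S))=0$, and the cycle class map is injective on $\CH^2(\bigwedge^2\mt(S))$.
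\end{proposition}

\begin{proof}
By Theorem \ref{thm_main}, there is a curve $C$ and an injection
$$
\textstyle\CH^i\left(\bigwedge^2\mt(S)\right)\hookrightarrow\CH^{i-1}\left(\mh^1(C)\otimes\mh^1(C)\right)\subset\CH^{i-1}(C\times C),
$$
which is induced by a morphism of motives and so preserves homological triviality. For $i=4$, the target vanishes since $C\times C$ is a surface. For $i=2$, we have $\CH^1(\mh^1(C)\otimes\mh^1(C))\simeq\End(J(C))_\QQ$, and this group injects into $H^1(C)\otimes H^1(C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_cycles}]
(1) Let $z,z'$ be integral $0$-cycles of degree zero. The cycle $z\times z'-z'\times z$ defines an element of $\CH^4(\bigwedge^2\mt(S))$, so it is torsion by Proposition \ref{prop_chow_wedge}. As $S\times S$ has trivial Albanese variety, its integral Chow group of $0$-cycles has no torsion (\cite{Roj}). This gives \eqref{eq_voisin}.

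(2) Set $\varphi:=\pi_{\mathrm{tr}}\circ\Gamma\circ\pi_{\mathrm{tr}}\in\End(\mt(S))$. It has the same action as $\Gamma$ on $\CH_0(S)_{\hom}$. The Hodge structure $T(S)$ is simple and $\varphi$ annihilates $H^{2,0}(S)$, so $\varphi$ is homologically trivial. As $\mt(S)$ is finite-dimensional, $\varphi$ is nilpotent.

If ${}^t\Gamma=-\Gamma$, then $\varphi\in\CH^2(\bigwedge^2\mt(S))$, and Proposition \ref{prop_chow_wedge} gives $\varphi=0$.

(3) This injectivity was conjectured in \cite{Voi08}. By the main theorem of \cite{Yin}, it holds for all $n$ if and only if $\mh(S)$ is finite-dimensional.
\end{proof}

We end with two further consequences. The second one uses, in addition, the Hodge conjecture for products of projective K3 surfaces, which is proven in the preprint \cite{OAIb}.

\begin{corollary}
Let $S$ and $S'$ be projective K3 surfaces satisfying \eqref{eq_star}.
\begin{enumerate}
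\item Every smooth projective moduli space of stable, possibly twisted, sheaves on $S$ has a Chow motive of abelian type.
\item Every isomorphism of rational Hodge structures $T(S)\simeq T(S')$, whether or not it is an isometry, is induced by an isomorphism $\mt(S)\simeq\mt(S')$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By \cite[Theorem 0.1]{Bul}, the motive of such a moduli space is a direct summand of a finite sum of Tate twists of motives of powers of $S$.

(2) By \cite{OAIb}, the isomorphism is induced by a morphism $\mt(S)\to\mt(S')$. Both motives are of abelian type, so Lemma \ref{lem_split} applies.
\end{proof}

\end{document}
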